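\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\PP}{\mathcal P}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\i}{\mathrm{i}}

\title[The light ray transform for time-analytic metrics]{Support theorems for the light ray transform\\ for metrics analytic in time only}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider Lorentzian metrics in dimension $1+n$, $n\ge3$, which are analytic in time and merely smooth in space. We prove a local support theorem and global injectivity for the light ray transform of functions and, up to the natural gauge, of tensor fields of any order. We also show that a time-analytic connection on Minkowski space is determined up to gauge by its parallel transport along light rays.
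\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a Lorentzian manifold of dimension $1+n$ and signature $(-,+,\dots,+)$. The light ray transform of a symmetric tensor field $f$ of order $m\ge0$ is
\[
L_\kappa f(\gamma)=\int\kappa(\gamma(s),\dot\gamma(s))\,f_{\gamma(s)}(\dot\gamma(s),\dots,\dot\gamma(s))\,\d s ,
\]
where $\gamma$ is an affinely parameterized lightlike geodesic and the weight $\kappa$ is positively homogeneous of degree zero in $\dot\gamma$. Boundary measurements for a wave equation determine this transform of a time-dependent potential \cite{S89,SY}. For $m=2$, it is the linearization of the Lorentzian scattering rigidity problem \cite{S24}.

The transform detects spacelike singularities and is blind to timelike ones \cite{LOSU}. Its inversion is therefore severely unstable \cite{BMO}, and injectivity cannot be passed from one metric to nearby ones by perturbation. To our knowledge, it has been established for two classes of metrics, up to conformal factors. The first is the analytic class. Stefanov \cite{S17} proved a support theorem for analytic metrics and weights under a foliation by lightlike-convex hypersurfaces; see \cite{MST} for a general theory. The second is the stationary class, treated by Feizmohammadi, Ilmavirta and Oksanen \cite{FIO} and by Oksanen, Paternain and Sarkkinen \cite{OPS}. There, a Fourier transform in time leads to a ray transform in space, to which the theory of Uhlmann and Vasy \cite{UV} and its tensor versions \cite{SUV,dHUZ} can be applied. For other metrics the question has been open even near the Minkowski one, see \cite[Section~9]{VW}.

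The wave equation suggests which common generalization to look for. Holmgren's theorem requires analyticity in all variables. Tataru \cite{T}, Robbiano and Zuily \cite{RZ} and H\"ormander \cite{H97} found that analyticity in time suffices, and Eskin \cite{E} used this to solve inverse boundary problems with time-analytic coefficients. The theorem in \cite{S17} is the integral geometry counterpart of Holmgren's. We prove the counterpart of Tataru's. The metric is analytic in time and only smooth in space, and $f$ is an arbitrary smooth tensor field. As an application, we invert the non-abelian light ray transform on Minkowski space for time-analytic connections. The injectivity of that transform is posed as an open question in \cite{OPS}.

We work with the transport equation $Xu=\kappa f$, where $X$ generates the lightlike geodesic flow. If $L_\kappa f=0$, it has a solution vanishing at both ends of each ray. The coefficients of $X$ are analytic in the velocity for every metric, and we use this together with their analyticity in time. The Minkowski case with $m=0$, $\kappa=1$ shows what to expect. There $\i(\tau+\xi\cdot\theta)\hat u=\hat f$ for unit $\theta$. Thus $\hat u$ is analytic in $\theta$ for timelike $(\tau,\xi)$, with a radius which shrinks at the light cone. Also, $\hat f$ vanishes at each covector, real or complex, which annihilates a lightlike direction.

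In Section~\ref{s3} we prove a version of the first fact: $u$ is microlocally analytic in the velocity where the time frequency is not too large. The proof iterates a weighted estimate over thinner and thinner tubes of rays. In Section~\ref{s4} we prove a version of the second. We represent time and velocity by weighted shift operators, and the positivity of their commutators gives a Carleman estimate which gains a full power of the large parameter.

Several tools are borrowed. The cutoffs are Ehrenpreis'. The rescaling of the tubes is a variant of the Penrose limit \cite{P}. The Gaussian regularization in time is a form of Tataru's \cite{T}. Carleman weights depending on the frequency in the velocity variable were used by Paternain and Salo \cite{PS} in negative curvature, and shift operators appear in planar tomography in \cite{ABK}.

Our results do not contain those of \cite{S17}: we need $n\ge3$ and smooth $f$, and our hypersurfaces are cylinders. It is asked in \cite{S17} whether the foliation can be replaced by the absence of conjugate points. We replace it by a somewhat stronger condition, see Definition~\ref{tame}, and do not settle that question in full.

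\section{Main results}
\subsection{Time-analytic metrics}
Throughout, $M=\R\times\Sigma$, where $\Sigma$ is a connected smooth manifold of dimension $n\ge3$, and $z=(t,x)$. A smooth function is \emph{analytic in some of its variables} if locally it extends to complex values of those variables as a smooth function holomorphic in them.

\begin{definition}
The metric $g$ is time-analytic if $\partial_t$ is timelike and the coefficients of $g$ in product charts are analytic in $t$.
\end{definition}

Let $\mathcal L$ be the bundle of lightlike vectors pointing to the future, as defined by $\partial_t$. They have the form $v=a(z,\theta)\partial_t+\theta$ with $0\ne\theta\in T_x\Sigma$, where $a$ is a linear form in $\theta$ plus the square root of a positive definite quadratic form. In the coordinates $(t,x,\theta)$, the geodesic vector field on $\mathcal L$ is
\begin{equation}\label{X}
X=\theta\cdot\partial_x+a\,\partial_t+b\cdot\partial_\theta ,
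\end{equation}
with $a$ and $b$ analytic in $(t,\theta)$.

If $m=0$, we allow any smooth nowhere vanishing weight $\kappa$ analytic in $(t,\theta)$. If $m\ge1$, we take $\kappa=1$. We call $f$ \emph{potential} if
\begin{equation}\label{pot}
f=\d^sf_1+gf_2
\end{equation}
with smooth symmetric tensors $f_j$ of order $m-j$. Here $\d^s$ is the symmetrized covariant derivative, the product is symmetrized, and tensors of negative order are zero. In particular, a potential function is zero.

Let $\PP_m(z)$ be the space of restrictions to $\mathcal L_z$ of homogeneous polynomials of degree $m$, with $\PP_{-1}=0$. Division by $g(v,v)$ as a polynomial in $\d t(v)$, and parity in $\theta$, show that $\theta^\alpha$, $|\alpha|=m$, and $a\theta^\alpha$, $|\alpha|=m-1$, form a basis of $\PP_m(z)$, and that the tensors vanishing on $\mathcal L$ are the multiples of $g$. So $f$ is potential if and only if $f=Xu_0$ on $\mathcal L$ for a section $u_0$ of $\PP_{m-1}$.

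\subsection{The local support theorem}
We regard $\rho\in C^\infty(\Sigma)$ as a function on $M$. Following \cite{S17}, the convexity condition at $z$ is
\begin{equation}\label{cvx}
\nabla^2\rho(v,v)>0\quad\text{for all $v\in\mathcal L_z$ with $\d\rho(v)=0$}.
\end{equation}

\begin{theorem}\label{thm_loc}
Let $g$ be time-analytic. Assume that $\rho=0$, $\d\rho\ne0$ and \eqref{cvx} hold at $z_0$. Let $f$ be a smooth symmetric tensor field near $z_0$, vanishing for $\rho>0$. Suppose that $L_\kappa f(\gamma)=0$ for all lightlike geodesic segments in some neighborhood of $z_0$ with both ends in $\{\rho>0\}$. Then $f$ is potential near $z_0$, with $f_1=0$ and $f_2=0$ for $\rho>0$. In particular, if $f$ is a function, then $f=0$ near $z_0$.
\end{theorem}

The theorem is local in time as well as in space. For that reason, it appears to be new even for static metrics.

\subsection{Global results}
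Along a lightlike geodesic $\gamma$, the Jacobi equation induces an equation $\ddot y+\mathcal R(s)y=0$ in the Euclidean bundle $\dot\gamma^\perp/\R\dot\gamma$, where the tidal curvature $\mathcal R$ is symmetric.

\begin{definition}\label{tame}
A compact lightlike geodesic segment is tame if there is a positive smooth function $\varphi(s)$ such that $\ddot\varphi+\varphi\mathcal R$ is negative definite along it.
\end{definition}

Short segments are tame, and so are all segments with $\mathcal R\le0$. Tame segments have no conjugate points. The converse holds, by Sturm theory, when $\mathcal R$ is scalar, as it is for conformally flat metrics.

\begin{theorem}\label{thm_glob}
Let $(M,g)$ be time-analytic and globally hyperbolic. Let $f$ be a smooth compactly supported symmetric tensor field, and let $\mathcal K=J^+(\supp f)\cap J^-(\supp f)$. Assume one of the following.

(a) Some $\rho\in C^\infty(\Sigma)$ satisfies \eqref{cvx} at each point of $\mathcal K$.

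(b) $\Sigma$ is not compact, and each lightlike geodesic segment in $\mathcal K$ is tame.

\noindent If $L_\kappa f=0$ on all maximal lightlike geodesics, then $f$ is potential, with $f_1$ and $f_2$ supported in $\mathcal K$.
\end{theorem}

Condition (a) allows conjugate points. It holds with $\rho=|x|^2$ if $g$ is close enough to the Minkowski metric in $C^1(\mathcal K)$. It also holds for $-\d t^2+c^{-2}(t,x)\,\d x^2$ under the Herglotz condition $x\cdot\partial_xc<c$, with no restriction on the size of $\partial_tc$.

\begin{theorem}\label{thm_conn}
Let $A_1$, $A_2$ be smooth one-forms on the Minkowski space $\R^{1+n}$, $n\ge3$, with values in complex $k\times k$ matrices. Assume that they are analytic in $t$ and vanish for $|x|\ge R$. If $\d+A_1$ and $\d+A_2$ have the same parallel transport along each complete lightlike line, then $A_2=G^{-1}\d G+G^{-1}A_1G$ for a smooth invertible matrix function $G$ equal to the identity for $|x|\ge R$.
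\end{theorem}

\section{Analytic regularity in the velocity variable}\label{s3}
All three theorems will follow from a study of the equation
\begin{equation}\label{tr}
(X+\mathcal A)u=\kappa f .
\end{equation}
Here $u$ is smooth and positively homogeneous of degree $m-1$ in $\theta$. Both $u$ and $f$ may be vector valued, and $\mathcal A$ is a matrix valued one-form analytic in $t$.

Below, $N$ is a large integer. A family of functions indexed by $N$ is \emph{tempered} if each derivative is bounded by a power of $N$. It is \emph{negligible} if, for some $c>0$, each derivative is $O(e^{-cN})$. By interpolation, a tempered family which is exponentially small in $L^2$ is locally negligible. The goal of this section is the following.

\begin{proposition}\label{pr_reg}
Let $u$ solve \eqref{tr} near the lift to $\mathcal L$ of a tame segment $\gamma_0$, and let it vanish near both ends. Let $(z_0,\theta_0)$ be an interior point of the lift. Then in a fixed neighborhood of $(z_0,\theta_0)$, for all large $N$, we have $u=u_1+u_2+u_3$ with tempered families $u_j$ such that

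(i) $u_1$ is holomorphic in $\theta$ in a fixed complex neighborhood of $\theta_0$, where it is $O(C^N)$ together with its first derivatives;

(ii) $u_2$ is negligible;

(iii) $u_3(\cdot,x,\theta)$ is the restriction of a function on $\R$ whose $L^2$ norm is $O(N^C)$ and whose Fourier transform vanishes on $(-N,N)$.

\noindent If $u=0$ for $\rho(x)>0$ near $(z_0,\theta_0)$, then the $u_j$ can be chosen with the same property.
\end{proposition}

\subsection{Norms and cutoffs}
We begin with a model. Its variables are $x=(s,y)\in J\times\R^{n-1}$, with $J$ a compact interval, and $w=(t,p)\in\R\times\R^{n-1}$. Put $h=1/N$, $D=-\i h\partial$ and $\Lambda=\langle D_w\rangle$. Let $\omega=(\tau,k)$ be the symbol of $D_w$, and let $\Pi_a$ be the Fourier projection onto $\{|\tau|\le a|k|\}$. With norms in $L^2(\d x\,\d w)$, set
\[
[v]_a=\|\Pi_a\Lambda^Nv\|+\|\Pi_a\Lambda^{N-1}D_yv\|,\qquad\|v\|_1=\|v\|+\|D_{y,w}v\| .
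\]
An \emph{$N$-cutoff} is a family of cutoff functions with $|D^\alpha\chi|\le C^{|\alpha|}$ for $|\alpha|\le3N$. They exist by \cite[Theorem~1.4.2]{H}. These bounds are preserved under products, and under composition with analytic functions.

\begin{lemma}\label{lem_mult}
Let $\vartheta(x,w)$ be supported in a fixed bounded set, with $|D_w^\alpha\vartheta|\le1$ for $|\alpha|\le2N$. If $a<a'$ and $0\le j\le N$, then
\[
\|\Pi_a\Lambda^j(\vartheta v)\|\le C^N\big(\|\Pi_{a'}\Lambda^jv\|+\|v\|\big).
\]
If $D_y\vartheta$ satisfies the same bounds, then $[\vartheta v]_a\le C^N([v]_{a'}+\|v\|_1)$.
\end{lemma}

\begin{proof}
On the Fourier side, $\vartheta$ acts by convolution with a function bounded by $C^N\langle\omega\rangle^{-2N}$. Let $\omega$ lie in the smaller cone. If $\omega'$ lies in the larger one, use $\langle\omega\rangle\le2\langle\omega-\omega'\rangle\langle\omega'\rangle$. Otherwise, use $\langle\omega\rangle\le C\langle\omega-\omega'\rangle$. Young's inequality gives the first estimate, and the second follows from it.
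\end{proof}

\subsection{A weighted estimate}
Fix a smooth positive definite symmetric matrix $B(s)$, and let
\[
X_0=\partial_s+p\cdot\partial_y+B(s)y\cdot\partial_p .
\]
Let $\psi$ solve $X_0\psi=0$, with $\psi=|y|^2+|w|^2$ at the left end of $J$. For each $s$, it is a positive definite quadratic form in $(y,w)$. Fix $R$ so that $|y|,|w|<R$ on $\{\psi\le4\}$. We call $c=\sum c_\alpha(x)w^\alpha$ \emph{$\eps$-small} if
\[
|c_\alpha|+|\partial_xc_\alpha|\le\eps^{|\alpha|+1}\quad\text{for $s\in J$, $|y|\le R$}.
\]
An \emph{$\eps$-perturbation} of $X_0$ is an operator $X_0+Y+q$, where $Y=\sum_{j=1}^nc^j\partial_{w_j}$ has real $\eps$-small coefficients, and $q$ is a matrix such that $h^{1/4}q$ is $\eps$-small.

Let $K\ge1$. In this section, constants $C$ do not depend on $K$, and constants $C_K$ may. Put
\[
\sigma=\frac{1+\tau^2}{\langle\omega\rangle^2},\qquad\Phi=\log\langle\omega\rangle-K\sigma,\qquad W=(\beta e^{N\Phi})(D_w),
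\]
where $\beta$ is an $N$-cutoff in the variable $\sigma$, equal to $1$ for $\sigma\le1/2$ and to $0$ for $\sigma\ge3/4$. Then
\begin{equation}\label{suppb}
|\tau|\le\langle\omega\rangle\le2|k|\quad\text{on $\supp\beta$}.
\end{equation}

\begin{lemma}\label{lem_W}
For each $K$ there are $\eps>0$ and $N_0$ with the following property. Let $N\ge N_0$, and let $G=-\i h(X_0+Y+q)+c^0$, where $X_0+Y+q$ is an $\eps$-perturbation and $c^0$ is an $\eps$-small scalar function. Then
\[
[v]_{1/4}\le C^Ne^{KN/8}\big(\|WGv\|+e^{-KN/2}[v]_3\big)+C_K^N\|v\|_1
\]
for all smooth $v$ supported in $\{\psi\le4\}$ and vanishing near the ends of $J$.
\end{lemma}

\begin{proof}
We first move $W$ through $G$. Fix a real $\chi\in C_0^\infty(\R^n_w)$, independent of $N$ and equal to $1$ for $|w|\le R+1$. Let $Z_j=\chi w_j-\i(\partial_j\Phi)(D_w)$, so that $\|Z_j\|\le C_K$. We have
\begin{equation}\label{Ww}
Ww_j=Z_jW+W_j+(1-\chi)w_jW,\qquad W_j=-\i h(e^{N\Phi}\partial_j\beta)(D_w).
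\end{equation}
By the Cauchy estimates, $|(h\partial_\omega)^\alpha(\beta e^{N\Phi})|\le C_K^N\langle\omega\rangle^{N-|\alpha|}$ for $|\alpha|\le2N$. The kernel of $W$ is therefore bounded by $C_K^N|w-w'|^{-2N}$ off the diagonal. Also, $\sigma\ge1/2$ on $\supp\partial\beta$. Hence, for $v'$ supported in $|w|\le R$,
\begin{equation}\label{rem}
\|(1-\chi)w_jWv'\|\le C_K^N\|v'\|,\qquad\|W_jv'\|\le Ce^{-KN/2}\|\Pi_2\Lambda^{N-1}v'\| .
\end{equation}
Write $Z^\alpha=Z_1^{\alpha_1}\cdots Z_n^{\alpha_n}$ and apply \eqref{Ww} $|\alpha|$ times. Each remainder is a product of $Z_j$'s times one of the two operators in \eqref{rem}, applied to a monomial times $v'$. Multiplying that monomial by an $N$-cutoff equal to $1$ for $|w|\le R$ and using Lemma~\ref{lem_mult}, we get
\[
\|Ww^\alpha v'-Z^\alpha Wv'\|\le C_K^{|\alpha|}\big(C^Ne^{-KN/2}\|\Pi_3\Lambda^{N-1}v'\|+C_K^N\|v'\|\big).
\]
We use this with $v'=v$ and $v'=D_wv$, and sum the Taylor series of the coefficients, with $\eps$ small in terms of $K$. For the term $p\cdot D_y$ we use \eqref{Ww} with $\chi$ replaced by $1$. With $V=Wv$ and $c(x,Z)=\sum c_\alpha(x)Z^\alpha$, the result is
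\begin{equation}\label{conj}
\|WGv-PV\|\le C^Ne^{-KN/2}[v]_3+C_K^N\|v\|_1,
\end{equation}
where
\[
P=H+\i S+\sum_{j}c^j(x,Z)D_{w_j}+c^0(x,Z)-\i hq(x,Z),\qquad H=-\i hX_0,\quad S=-(\partial_k\Phi)(D_w)\cdot D_y .
\]

We next bound $P$ from below. The operators $H$ and $S$ are symmetric. Let $H'$ be the real part of $\sum c^j(x,Z)D_{w_j}+c^0(x,Z)$, and let $S'$ be the imaginary part of
\[
\sum_j\big(c^j(x,Z)-c^j(x,\chi w)\big)D_{w_j}+c^0(x,Z).
\]
Since $c^1,\dots,c^n$ are real, $P$ differs from $P'=(H+H')+\i(S+S')$ by an operator of norm $O(h^{3/4})$. Moreover,
\begin{equation}\label{sq}
\|P'V\|^2\ge\|(S+S')V\|^2+\big(\i[H+H',S+S']V,V\big).
\end{equation}

Let $\eta$ be the symbol of $D_y$. Then $\i[H,S]$ is the Fourier multiplier $h(\partial_k^2\Phi(\eta,\eta)+Bk\cdot\partial_k\Phi)$. Regard $\Phi$ as a function of $|k|^2$, with $\tau$ fixed. Its derivatives satisfy $\Phi'=(\frac12+K\sigma)\langle\omega\rangle^{-2}$ and $|\Phi''|\le C_K\langle\omega\rangle^{-4}$. Since $S=-2\Phi'k\cdot\eta$,
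\begin{equation}\label{pos}
h^{-1}\i[H,S]=2\Phi'(|\eta|^2+Bk\cdot k)+4\Phi''(k\cdot\eta)^2\ge\frac{|\eta|^2+Bk\cdot k}{\langle\omega\rangle^2}-C_KS^2 .
\end{equation}

The other commutators are small. Indeed, $H'$ and $S'$ are series of words in the letters $\chi w_j$, $(\partial_j\Phi)(D_w)$ and $D_{w_j}$. These have orders $0$, $-1$ and $1$ on the Sobolev scale defined by $\Lambda$, and a letter of the last kind occurs at most once in each word. The words in $H'$ have order at most $1$, and those in $S'$ at most $0$. The commutator of a letter with another letter, or with $p_j$ (counted as having order $0$), is $h$ times a uniformly bounded operator of order one less than the sum of the two orders. A commutator with $D_x$ differentiates the coefficients $c_\alpha$ and produces a factor $h$. We expand by the Leibniz rule; the resulting series converge because the coefficients are $\eps$-small. In $[H',S]$ and in $[p\cdot D_y,S']=[p,S']\cdot D_y+p\cdot[D_y,S']$, the factor in front of $D_y$ has order $-1$. Thus $\|S'\|\le C_K\eps$, and $[H',S]$, $[H,S']$ and $[H',S']$ contribute to \eqref{sq} at most
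\[
C_K\eps h\,\|V\|\big(\|V\|+\|pV\|+\|\Lambda^{-1}D_yV\|\big).
\]
By \eqref{rem}, $\|pV\|\le C\|V\|+C_K^N\|v\|$. To handle the last term of \eqref{pos}, we use $\|SV\|^2\le2\|(S+S')V\|^2+C_K\eps^2\|V\|^2$. For $\eps$ and $h$ small, \eqref{suppb}, \eqref{sq} and \eqref{pos} now give
\[
\|V\|+\|\Lambda^{-1}D_yV\|\le Ch^{-1/2}\|PV\|+C_K^N\|v\| .
\]

Finally, $\sigma\le1/8$ if $|\tau|\le|k|/4$ and $\langle\omega\rangle\ge4$. Hence
\[
[v]_{1/4}\le e^{KN/8}\big(\|V\|+\|\Lambda^{-1}D_yV\|\big)+4^N\|v\|_1 ,
\]
and the lemma follows from \eqref{conj}.
\end{proof}

Let $\chi^0$, $\chi^1$, $\chi^2$ be $N$-cutoffs in the variable $\psi$, passing from $1$ to $0$ on the intervals $[1/16,1/8]$, $[1,2]$ and $[2,3]$, respectively.

\begin{lemma}\label{lem_step}
Given $\mu>0$ and $C_0$, there are $\eps>0$, $N_0$ and $C_1$ with the following property. Let $N\ge N_0$, let $X_0+Y+q$ be an $\eps$-perturbation, and let $(X_0+Y+q)U=F$ on $\{\psi\le4\}$. Assume that $U$ is smooth and vanishes near the ends of $J$, that $|U|+|\partial U|\le C_0$, and that $|\partial_p^\alpha F|\le C_0\alpha!$ for all $\alpha$. Then
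\[
[\chi^0U]_{1/5}\le\mu^N[\chi^2U]_4+C_1^N .
\]
\end{lemma}

\begin{proof}
Let $v=e^{-KN\psi}\chi^1U$ and $c^0=-\i KY\psi$. Given $K$, Lemma~\ref{lem_W} applies if $\eps$ is small enough, and
\[
Gv=-\i he^{-KN\psi}\big(\chi^1F+(Y\chi^1)\chi^2U\big).
\]
The Cauchy estimates on polydiscs of radius $1/K$ show that on $\{\psi\le4\}$,
\[
|D_{y,w}^\alpha e^{\pm KN\psi}|\le(CK^3)^Ne^{\pm KN\psi},\qquad|\alpha|\le3N .
\]
By \eqref{suppb}, the symbol of $W$ is at most $2^N|k|^N$, so the term with $F$ contributes at most $C_K^N$ to $\|WGv\|$. We have $\psi\ge1$ on $\supp Y\chi^1$ and $\psi\le1/8$ on $\supp\chi^0$. Lemma~\ref{lem_mult} then yields
\begin{align*}
\|WGv\|&\le(CK^3)^Ne^{-KN}[\chi^2U]_4+C_K^N,\\
[v]_3&\le(CK^3)^N[\chi^2U]_4+C_K^N,\\
[\chi^0U]_{1/5}&\le(CK^3)^Ne^{KN/8}[v]_{1/4}+C_K^N .
\end{align*}
With Lemma~\ref{lem_W}, this proves the estimate with $CK^6e^{-K/4}$ in place of $\mu$. It remains to take $K$ large.
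\end{proof}

\subsection{Proof of Proposition~\ref{pr_reg}}
The right-hand side in Lemma~\ref{lem_step} involves a larger tube and a wider cone than the left-hand side. An anisotropic scaling will compensate for both.

\emph{Step 1: coordinates along $\gamma_0$.} Write $\gamma_0(s)=(t_0(s),x_0(s))$, and let $\pi$ be the projection onto $\Sigma$. Choose fields $e_1,\dots,e_{n-1}\perp\dot\gamma_0$ which give a parallel orthonormal frame of $\dot\gamma_0^\perp/\R\dot\gamma_0$. Put $e(s,y)=\varphi(s)\sum y^ie_i(s)$, with $\varphi$ as in Definition~\ref{tame}. Using the exponential map of any Riemannian metric on $\Sigma$, we pull everything back by
\[
(s,y,t)\longmapsto\Big(t_0(s)+\d t(e(s,y))-\frac{t}{g(\partial_t,\dot\gamma_0(s))},\ \exp_{x_0(s)}\pi_*e(s,y)\Big).
\]
This is a local diffeomorphism for small $y$, because $\partial_t\notin\dot\gamma_0^\perp$. It changes $t$ affinely for each fixed $x$, so it preserves analyticity in $t$. We then replace $s$ by $\int\varphi^{-2}\d s$, and write $\theta=\theta^s(\partial_s+p\cdot\partial_y)$ and $u=(\theta^s)^{m-1}U(s,y,t,p)$. Equation \eqref{tr} becomes
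\[
(\tilde X+q)U=F,\qquad\tilde X=\partial_s+p\cdot\partial_y+\tilde a\,\partial_t+\tilde b\cdot\partial_p .
\]
Here $\tilde a$, $\tilde b$, $q$ are analytic in $(t,p)$, $F$ is analytic in $p$, and $\gamma_0$ is the curve $(y,t,p)=0$.

For a variation of a lightlike geodesic $\gamma$ through lightlike geodesics, the scalar product of the variation field with $\dot\gamma$ is constant. At $\gamma_0$, this says that $\delta t$ is constant. If $\delta t=0$, then $\varphi\,\delta y$ solves the Jacobi equation in the affine parameter. In the new parameter this reads $\delta y''=B\,\delta y$, where
\[
B=-\varphi^3(\ddot\varphi+\varphi\mathcal R)>0 .
\]
We define $X_0$ with this $B$. Thus $\tilde a$ vanishes to second order on $\gamma_0$, and the linear part of $\tilde b$ is $By$ plus a multiple of $t$.

\emph{Step 2: scaling.} Let $\gamma=(y_\gamma,t_\gamma,p_\gamma)(s)$ be an integral curve of $\tilde X$ near $\gamma_0$. Orthogonality to $\dot\gamma$ has the form $\delta t=\nu_\gamma(s)\cdot\delta y$, where $\nu_\gamma$ depends smoothly on $\gamma$ and $\nu_{\gamma_0}=0$. As noted above, the linearized flow along $\gamma$ preserves this relation. For $0<d\le1$, define the \emph{$(\gamma,d)$ coordinates} by
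\[
y=y_\gamma+dy',\qquad p=p_\gamma+dp',\qquad t=t_\gamma+d\,\nu_\gamma\cdot y'+d^{3/2}t' .
\]
In them $\tilde X=X_0+Y$, where $Y$ contains only $\partial_{t'}$ and $\partial_{p'}$ and vanishes on $\gamma$. By the invariance just mentioned, the linear part of $Yt'$ is a multiple of $t'$. This term, and the terms of $Yp'$ linear in $(y',p')$, do not depend on $d$ and vanish when $\gamma=\gamma_0$. All other terms carry a factor $d^{1/2}$ at least. For $|\alpha|\ge2$, the coefficients of $(t',p')^\alpha$ are $O(C^{|\alpha|}d^{|\alpha|-3/2})$ in $C^1$. Those of $q$ are $O((Cd)^{|\alpha|})$ for all $\alpha$.

Consequently, for any given $\eps$, the operator $\tilde X+q$ is an $\eps$-perturbation of $X_0$ for all $\gamma$ near $\gamma_0$, all small $d$ and all large $N$. Let $U_{\gamma,d}$ be $U$ in these coordinates. Each of its derivatives is bounded uniformly in $(\gamma,d)$, and the hypotheses of Lemma~\ref{lem_step} hold with a fixed $C_0$.

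\emph{Step 3: iteration.} Let $E(\gamma,d)=[\chi^0U_{\gamma,d}]_{1/5}$ and $\delta=1/625$. We work in the $(\gamma,d)$ coordinates. Since $\tilde X\psi=O(\eps)$, the integral curves meeting $\{\psi\le3\}$ stay in $\{\psi<4\}$. Choose a sufficiently fine net among their initial points. By Gronwall's inequality, we obtain a bounded number of integral curves $\gamma_i$ such that the sets $\{\psi\le1/16\}$, taken in the $(\gamma_i,\delta d)$ coordinates, cover $\{\psi\le3\}$. In the unscaled variables, each $\gamma_i$ is within $Cd$ of $\gamma$.

Let $\chi_i^0$ be $\chi^0$ in the $(\gamma_i,\delta d)$ coordinates. Then
\[
\chi^2U=\sum_i\vartheta_i\chi_i^0U,\qquad\vartheta_i=\chi^2\prod_{j<i}(1-\chi_j^0),
\]
and Lemma~\ref{lem_mult} gives $[\chi^2U]_4\le C^N(\max_i[\chi_i^0U]_5+1)$. Passing to the $(\gamma_i,\delta d)$ coordinates multiplies $\tau$ by $\delta^{3/2}$ and $k$ by $\delta$. It therefore maps the cone $|\tau|\le5|k|$ onto $|\tau|\le|k|/5$. It turns $D_y$ into a combination of $D_y$ and $D_t$ with coefficients depending on $s$ only, and these are bounded because $\nu_\gamma-\nu_{\gamma_i}=O(d)$. Hence
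\[
[\chi^2U_{\gamma,d}]_4\le C^N\big(\max_iE(\gamma_i,\delta d)+1\big),
\]
with $C$ independent of $\gamma$, $d$ and small $\eps$. Take $\mu=1/(2C)$ in Lemma~\ref{lem_step}. Then
\[
E(\gamma,d)\le2^{-N}\max_iE(\gamma_i,\delta d)+C_2^N .
\]
We iterate this, starting from $(\gamma_0,d_0)$ with $d_0$ small. All curves that occur are within $Cd_0\sum_j\delta^j$ of $\gamma_0$, so the inequality applies at every step. For fixed $N$, the numbers $E(\gamma,d)$ are bounded, because $U$ is smooth. Letting the number of steps tend to infinity, we obtain
\begin{equation}\label{an}
E(\gamma_0,d_0)\le2C_2^N .
\end{equation}

\emph{Step 4: the decomposition.} Let $\lambda_0\ge2C_2$. Split $\chi^0U_{\gamma_0,d_0}$ by Fourier projections in $w$ onto the sets
\[
\{|k|\le\lambda_0\},\qquad\{|k|>\lambda_0,\ |\tau|\le|k|/5\},\qquad\{|k|>\lambda_0,\ |\tau|>|k|/5\}.
\]
Each Sobolev norm of each part is bounded by a power of $N$, so the parts are tempered. The first is entire in $p$, and it is $O(C^N)$ with its first derivatives for $|\Im p|\le1$. The second is $O(2^{-N})$ in $L^2$ by \eqref{an}. The third has only time frequencies of size at least $\lambda_0N/5$.

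Now return to the original variables. For fixed $x$, the change in $t$ is affine, $p$ is a rational function of $\theta$, and $\theta^s$ is linear in $\theta$. So (i)--(iii) hold if $\lambda_0$ is large. The projections act at fixed $x$, which gives the last assertion when $d_0$ is small. \qed

\section{Unique continuation}\label{s4}
Let $\rho=0$ and $\d\rho\ne0$ at $z_0$. Let $\Theta$ be the set of $\theta$ at $z_0$ with $\d\rho(\theta)=0$, normalized by $|\theta|=1$ in some chart. No convexity is assumed in the next statement.

\begin{proposition}\label{pr_uc}
Suppose that each point of $\{z_0\}\times\Theta$ is interior to the lift of a tame segment, that $u$ solves \eqref{tr} near these lifts, and that it vanishes near their ends. Suppose also that $u=0$ for $\rho>0$ near $\{z_0\}\times\Theta$. Then there is a section $u_0$ of $\PP_{m-1}$ near $z_0$, vanishing for $\rho>0$, such that $u=u_0$ near $\{z_0\}\times\Theta$ and $\kappa f=(X+\mathcal A)u_0$ near $z_0$.

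If near $z_0$ the function $u$ is a solution for all $\theta$ and vanishes for $\rho>0$, then $u=u_0$ for all $\theta$ over a neighborhood of $z_0$.
\end{proposition}

We choose coordinates in which $z_0=0$ and
\[
\rho=|x|^2-\phi(x),\qquad\phi(x)=x^1+\dots+x^n .
\]
This is possible because both $\rho$ and $|x|^2-\phi$ have non-zero differentials at the origin. Fix a thin open neighborhood $\Omega=-\Omega$ of $\Theta$ in $\R^n\setminus0$. By compactness, there is $r_1>0$ such that for each $\theta_0\in\overline\Omega$ the decomposition of Proposition~\ref{pr_reg} holds, with uniform constants, for $z$ near $0$ and $|\theta^i-\theta_0^i|\le r_1$.

Choose finitely many $\eta_j\in C_0^\infty(\Omega)$ so that the functionals $\int(\cdot)\,\eta_j\,\d\theta$ form a basis of the dual of $\PP_{m-1}(0)$. There are none if $m=0$. For $z$ near $0$, let $u_0(z)\in\PP_{m-1}(z)$ give the same values of these functionals as $u(z,\cdot)$. We replace $u$ by $u-u_0$ and change $f$ accordingly. Since $u_0$ is analytic in $\theta$, it can be absorbed in $u_1$. We now have
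\begin{equation}\label{gauge}
\int u\,\eta_j\,\d\theta=0\quad\text{for all $j$},
\end{equation}
and we will show that $u=0$ for $\theta\in\Omega$ and $z$ near $0$.

\subsection{An elliptic estimate}
This is the only place where $n\ge3$ is needed. Let $l=m+n+1$.

\begin{lemma}\label{lem_ell}
Let $0\ne\zeta\in\C^n$, with $\Re\zeta$ a multiple of $\d\phi$. Let $f\in\PP_m(0)$, and let $u\in C^\infty(\Omega)$ satisfy \eqref{gauge}. Then, with $C$ independent of $\zeta$,
\[
|f|\le C\|\kappa(0,\cdot)f-(\zeta\cdot\theta)u\|_{H^l(\Omega)} .
\]
\end{lemma}

\begin{proof}
By rescaling $u$, assume $|\zeta|=1$. Let $\mathcal E=\kappa f-(\zeta\cdot\theta)u$, and let $\epsilon=\|\mathcal E\|_{H^l}$. It controls $m+1$ derivatives of $\mathcal E$ on compact subsets of $\Omega$. Since $n\ge3$, there is $\theta_*\in\Theta$ with $\zeta\cdot\theta_*=0$. If $m=0$, evaluation at $\theta_*$ proves the lemma.

Let $m\ge1$. Write $f=P_1+a_0P_2$, where $a_0>0$ is the even part of $a(0,\cdot)$, and $P_1$, $P_2$ are homogeneous polynomials in $\theta$ of degrees $m$ and $m-1$. The two terms have opposite parities. Separating even and odd parts gives $P_i=(\zeta\cdot\theta)v_i+\mathcal E_i$, with $v_i$ smooth and $\mathcal E_i=O(\epsilon)$ in $C^m$ near $\Theta$. Let $e\in\C^n$ be a unit vector with $\zeta\cdot e=0$. Then $e\cdot\partial_\theta$ commutes with $\zeta\cdot\theta$. Applying $(e\cdot\partial_\theta)^{m+1-i}$ at $\theta_*$, we find $P_i(e)=O(\epsilon)$. Now $P_i$ minus its composition with the orthogonal projection onto $\ker\zeta$ is divisible by $\zeta\cdot\theta$. Hence
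\[
f=(\zeta\cdot\theta)f'+f'',\qquad f'\in\PP_{m-1}(0),\quad|f''|\le C\epsilon ,
\]
and $(\zeta\cdot\theta)(f'-u)=\mathcal E-f''$.

Choose $i$ with $|\zeta_i|\ge n^{-1/2}$. On each line parallel to the $\theta^i$ axis and meeting $\Omega$, we have $\zeta\cdot\theta=\zeta_i(\theta^i-c)$ with a bounded $c\in\C$. For any test function $v$ on that line,
\[
\int v\,\d\theta^i=-\int\log(\theta^i-c)\,\partial_{\theta^i}\big((\theta^i-c)v\big)\,\d\theta^i .
\]
Take $v=(f'-u)\eta_j$, integrate in the other variables, and use \eqref{gauge}. This gives $\int f'\eta_j\,\d\theta=O(\epsilon)$ for all $j$. Therefore $|f'|\le C\epsilon$.
\end{proof}

\subsection{Time as a shift operator}
Write $\kappa f=\sum_\nu f_\nu(z)\kappa_\nu(z,\theta)$, where the $\kappa_\nu$ are $\kappa$ times the basis of $\PP_m$ given in Section~2. They are analytic in $(t,\theta)$. After dilating $t$ and decreasing $r_1$, we can assume that the decompositions of $u$ hold for $|t|\le1$, $|x|\le2r_0$, with some $r_0>0$, and that $a$, $b$, $\mathcal A$, $\kappa_\nu$ are holomorphic near $|t|\le2$, $|\theta^i-\theta_0^i|\le r_1$. The interval in (iii) becomes $(-cN,cN)$. By dilating more and decreasing $r_0$, we also make $\kappa_\nu(t,x,\cdot)-\kappa_\nu(0,\cdot)$ as small in $C^l(\overline\Omega)$ as we wish, for complex $|t|\le2$ and $|x|\le2r_0$. The required smallness depends only on the constant in Lemma~\ref{lem_ell}; see \eqref{second}.

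Define $\mathbf e(t)\in\ell^2$ and a contraction $T$ of $\ell^2$ by
\[
e_j(t)=\Big(\frac{N^j}{j!}\Big)^{1/2}t^je^{-Nt^2},\qquad(Tc)_j=\Big(\frac{\min(j+1,N)}N\Big)^{1/2}c_{j+1},\qquad j\ge0 .
\]
Then $\|[T,T^*]\|\le1/N$. The identities
\[
t\mathbf e=T\mathbf e,\qquad\partial_t\mathbf e=N(T^*-2T)\mathbf e
\]
are exact in the components $j<N$. Since $\sum(3/2)^je_j(t)^2\le1$ for real $t$, they hold for $|t|\le1$ with errors $O(e^{-cN})$ in $\ell^2$. Moreover,
\[
\|\mathbf e(t+\i t')\|=e^{N(3t'^2-t^2)/2}.
\]
Shifting the contour shows that the ordinary Fourier transform of $\mathbf e$ is $O(e^{-\tau^2/(6N)})$.

Fix $\chi\in C_0^\infty(-1,1)$ equal to $1$ for $|t|\le1/2$, and let $Qv=\int\chi(t)v(t)\mathbf e(t)\,\d t$. If $v$ is a fixed smooth function and $c$ is holomorphic near $|t|\le2$, then modulo negligible terms,
\[
Q(cv)=c(T)Qv,\qquad Q\partial_tv=N(2T-T^*)Qv .
\]
Put $V=Qu$ and $F_\nu=Qf_\nu$. By \eqref{X} and \eqref{tr}, modulo a negligible term,
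\begin{equation}\label{red}
\mathcal XV=\sum_\nu\kappa_\nu(T,x,\theta)F_\nu ,
\end{equation}
where
\[
\mathcal X=\theta\cdot\partial_x+Na(T,x,\theta)(2T-T^*)+b(T,x,\theta)\cdot\partial_\theta+\mathcal A(T,x,\theta).
\]
All terms in \eqref{red}, including the error, vanish for $\rho>0$.

Fix $\theta_0\in\overline\Omega$. The family $Qu_2$ is negligible. So is $Qu_3$, by (iii), the bound on the Fourier transform of $\mathbf e$, and the exponential smallness of $(1-\chi)\mathbf e$. Thus $V_1=Qu_1$ differs from $V$ by a negligible term. The error made by substituting $V_1$ in \eqref{red} is holomorphic and $O(C^N)$ on the polydisc of radius $r_1$ about $\theta_0$, and it is exponentially small at the real points. We apply the two constants theorem in one variable at a time. The harmonic measure of a diameter of a disc tends to $1$ at the center. So there is $r\in(0,r_1/4)$, independent of $\theta_0$, such that
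\begin{equation}\label{cplx}
\mathcal XV_1=\sum_\nu\kappa_\nu(T,x,\theta)F_\nu+O(e^{-cN})\quad\text{for complex $\theta$ with $|\theta^i-\theta_0^i|\le2r$}.
\end{equation}

\subsection{A Carleman estimate}
Write $\theta=\theta_0+rp$, now with $p\in\C^n$. Define $\varrho_j>0$ by
\[
\varrho_{-1}=0,\qquad\varrho_j^2-\varrho_{j-1}^2=2^{-j}+N^{-1}\mathbf 1_{j<N}\quad(j\ge0),
\]
so that $1\le\varrho_j^2\le3$ for $j\ge0$. Let $\mathcal H$ be the Hilbert space of power series $U=\sum U_\alpha p^\alpha$, with coefficients in $\ell^2$ (or in a finite sum of copies of it) and with
\[
\|U\|_{\mathcal H}^2=\sum_\alpha\|U_\alpha\|^2\prod_{i=1}^n\prod_{0\le j<\alpha_i}\varrho_j^2 .
\]
This norm is bounded by a constant times the supremum over $|p_i|\le2$.

Let $S_i$ be multiplication by $p_i$. Let $\Pi$ be the projection onto the terms with $|\alpha|\ge N$, and set
\[
E_ip^\alpha=\frac{\min(\alpha_i,N)}N\,\frac{p^\alpha}{p_i},\qquad\Gamma_ip^\alpha=(2^{-\alpha_i}+N^{-1})p^\alpha .
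\]
Then $\partial_{p_i}=NE_i$ on $\ker\Pi$. The Taylor coefficients in $p$ of $V_1$ and $\partial_xV_1$ are $O(C^N(r/r_1)^{|\alpha|})$. After decreasing $r$, we therefore have
\begin{equation}\label{tail}
\|\Pi V_1\|_{\mathcal H}+\|\Pi\partial_xV_1\|_{\mathcal H}+\|(\partial_p-NE)V_1\|_{\mathcal H}=O(e^{-cN}).
\end{equation}
We now fix $r$. Let $\partial_i^\lambda=\partial_{x^i}+\lambda$, and let
\[
P=P_0+N\mathcal B,\qquad P_0=\sum_i(\theta_0^i+rS_i)\partial_i^\lambda,
\]
\[
\mathcal B=a(T,x,\theta_0+rS)(2T-T^*)+r^{-1}b(T,x,\theta_0+rS)\cdot E .
\]
Thus $P$ is $e^{-\lambda\phi}(\mathcal X-\mathcal A)e^{\lambda\phi}$, with $\partial_p$ replaced by $NE$. With norms in $L^2(\d x;\mathcal H)$, put
\[
\|U\|_\Gamma^2=\sum_i\|\Gamma_i^{1/2}U\|^2 .
\]
Then $\|U\|^2\le N\|U\|_\Gamma^2$. Also, $\|U\|_\Gamma^2\ge\sum2^{-|\alpha|}\|U_\alpha\|^2$. So $\|U\|_\Gamma$ controls, uniformly in $N$, the $L^2(\d x)$ norm of each $p$-derivative of $U$ for $|p_i|\le1/2$.

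\begin{lemma}\label{lem_C}
There are $K_0$ and $C$ such that for $\lambda\ge K_0N$ and $U\in C_0^\infty(\{|x|<2r_0\};\mathcal H)$,
\[
\lambda\|U\|_\Gamma\le C\|PU\|+C\sum_i\|\Pi\partial_i^\lambda U\| .
\]
\end{lemma}

\begin{proof}
We have $\|PU\|^2\ge\|PU\|^2-\|P^*U\|^2=([P^*,P]U,U)$. The operators $\partial_i^\lambda$ and their adjoints commute, and $[S_i^*,S_j]=0$ for $i\ne j$. The operator $[S_i^*,S_i]$ is diagonal, with entries $\varrho_{\alpha_i}^2-\varrho_{\alpha_i-1}^2$, so $[S_i^*,S_i]\ge\Gamma_i-\Pi$. Therefore
\[
([P_0^*,P_0]U,U)\ge r^2I^2-r^2\sum_i\|\Pi\partial_i^\lambda U\|^2,\qquad I^2:=\sum_i\|\Gamma_i^{1/2}\partial_i^\lambda U\|^2 .
\]
Since $\partial_{x^i}$ is skew-symmetric, $I\ge\lambda\|U\|_\Gamma$.

In the normalized monomial basis, $S_i$ and $E_i^*$ raise $\alpha_i$ from $j$ to $j+1$, with weights $\varrho_j$ and $\min(j+1,N)/(N\varrho_j)$. These weights are bounded, and consecutive ones differ by $O(2^{-j}+N^{-1})$. Hence the commutator of any two of $S_i,S_i^*,E_i,E_i^*$ has the form $\Gamma_i^{1/2}O(1)\Gamma_i^{1/2}$. After conjugation by $\Gamma_i^{\pm1/2}$, these four operators have norms less than $3$. Operators with different indices commute with each other, and all of them commute with $T$ and $T^*$.

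In the series for $\mathcal B$, the coefficients of $T^jS^\alpha$ are $O(2^{-j}4^{-|\alpha|})$ in $C^1_x$. The Leibniz rule and the bound $\|[T,T^*]\|\le1/N$ give
\[
[S_i^*,\mathcal B]=\Gamma_i^{1/2}O(1)\Gamma_i^{1/2},\qquad|([\mathcal B^*,\mathcal B]U,U)|\le C\|U\|_\Gamma^2,\qquad\|\partial_x\mathcal B\|\le C .
\]
Since
\[
[P_0^*,\mathcal B]=\sum_i\Big(r(\partial_i^\lambda)^*[S_i^*,\mathcal B]-(\partial_{x^i}\mathcal B)(\theta_0^i+rS_i^*)\Big),
\]
the terms of $([P^*,P]U,U)$ containing $\mathcal B$ are bounded by
\[
CNI\|U\|_\Gamma+CN\|U\|^2+CN^2\|U\|_\Gamma^2\le C\Big(\frac N\lambda+\frac{N^2}{\lambda^2}\Big)I^2 .
\]
This is at most $r^2I^2/2$ if $K_0$ is large.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr_uc}]
Let $\chi_0\in C_0^\infty(\{|x|<2r_0\})$ be equal to $1$ for $|x|\le r_0$. Let $\lambda=KN$, and put
\[
U=e^{-\lambda\phi}\chi_0V_1,\qquad\tilde V=e^{-\lambda\phi}\chi_0V,\qquad\tilde F=(e^{-\lambda\phi}\chi_0F_\nu)_\nu .
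\]
The functions $V$, $V_1$, $F_\nu$ and all the errors above are supported in $\{\phi\ge|x|^2\}$. On that set $e^{-\lambda\phi}\le1$, and $e^{-\lambda\phi}\le e^{-KNr_0^2}$ where $\d\chi_0\ne0$. So for large $K$, the terms containing $\d\chi_0$ are exponentially small, even after multiplication by $C^N$. Below, $C$ is independent of $K$.

By \eqref{cplx} and \eqref{tail}, $\|PU\|\le C\|\tilde F\|+C\|U\|+O(e^{-cN})$. We apply Lemma~\ref{lem_C} and absorb $\|U\|\le N^{1/2}\|U\|_\Gamma$. This gives $\lambda\|U\|_\Gamma\le C\|\tilde F\|+O(e^{-cN})$. Finitely many cubes $|\theta^i-\theta_0^i|<r/2$ cover $\overline\Omega$, and on each of them $V-V_1$ is negligible. Hence
\begin{equation}\label{first}
KN\|\tilde V\|_{L^2_xH^{l+1}(\Omega)}\le C\|\tilde F\|+O(e^{-cN}).
\end{equation}

Next, take the Fourier transform in $x$ of
\[
\sum_\nu\kappa_\nu(0,\theta)\tilde F_\nu-\sum_i\theta^i\partial_i^\lambda\tilde V .
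\]
Apply Lemma~\ref{lem_ell} to each component, with $\zeta=\i\xi+\lambda\,\d\phi$. This is allowed because $\tilde V$ satisfies \eqref{gauge}. By Plancherel's theorem, \eqref{red}, and the smallness of $\kappa_\nu(T,x,\cdot)-\kappa_\nu(0,\cdot)$,
\begin{equation}\label{second}
\|\tilde F\|\le\tfrac12\|\tilde F\|+CN\|\tilde V\|_{L^2_xH^{l+1}(\Omega)}+O(e^{-cN}).
\end{equation}
We fix $K$ so large that \eqref{first} and \eqref{second} imply $\|\tilde V\|=O(e^{-cN})$. Then $V=O(e^{-cN/2})$ in $L^2(\mathcal O\times\Omega)$, where $\mathcal O=\{|x|<r_0,\ K\phi<c/2\}$.

For real $t_1$, the sequence $c_j=(N^j/j!)^{1/2}(2t_1)^je^{-Nt_1^2}$ has norm $e^{Nt_1^2}$, and $\sum c_je_j(t)=e^{-N(t-t_1)^2}$. Therefore
\[
\Big\|\Big(\frac N\pi\Big)^{1/2}\int e^{-N(t-t_1)^2}\chi(t)u(t,\cdot)\,\d t\Big\|_{L^2(\mathcal O\times\Omega)}=O\big(N^{1/2}e^{N(t_1^2-c/2)}\big).
\]
Letting $N\to\infty$, we get $u(t_1,\cdot)=0$ on $\mathcal O\times\Omega$ for all small $t_1$.

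For the original $u$, this says that $u=u_0$ for $\theta\in\Omega$ and $z$ near $z_0$. Then $\kappa f=(X+\mathcal A)u_0$ for $\theta\in\Omega$, and for all $\theta$ by analyticity. For the last assertion, note that $u-u_0$ solves the homogeneous transport equation near $z_0$ and vanishes for $\rho>0$. The unit vectors $\theta\notin\Omega$ are uniformly transversal to $\{\rho=0\}$. So $u-u_0$ vanishes for these directions too, over a smaller neighborhood of $z_0$.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm_loc}]
Let $\gamma_{z,\theta}$ be the geodesic issued from $(z,\theta)\in\mathcal L$. By \eqref{cvx}, we can fix a small $\eps>0$ so that the following holds for $(z,\theta)$ close enough to $\{z_0\}\times\Theta$. The segment $\gamma_{z,\theta}|_{[-\eps,\eps]}$ is tame and lies in the given neighborhood of $z_0$. The function $\rho$ is strictly convex along it and positive at both ends.

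Define $u$ along these segments by integrating $\kappa f$ from the past end, and extend it by homogeneity. It is smooth and solves $Xu=\kappa f$. On each segment, the set where $\rho\le0$ is an interval, and the total integral is zero. So $u=0$ wherever $\rho>0$. Proposition~\ref{pr_uc} gives $\kappa f=Xu_0$ near $z_0$, with $u_0=0$ for $\rho>0$. Represent $u_0$ by a tensor $f_1$ using the basis in Section~2, and divide $f-\d^sf_1$ by $g$. This gives \eqref{pot}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_glob}]
By global hyperbolicity, $\mathcal K$ is compact, and each maximal lightlike geodesic meets it in a compact interval, possibly empty; see \cite[Chapter~14]{O}. Let $u(z,\theta)$ be the integral of $\kappa f$ over the past half of $\gamma_{z,\theta}$. This function is smooth, since each geodesic, together with its neighbors, crosses a Cauchy surface lying to the past of $\mathcal K$. It solves $Xu=\kappa f$ and vanishes outside $J^+(\supp f)$. Since $L_\kappa f=0$, it also vanishes outside $J^-(\supp f)$.

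Subtract from $u$ its fiberwise orthogonal projection onto $\PP_{m-1}$, defined by the $L^2$ product on the unit spheres of some Riemannian metric on $\Sigma$. Change $f$ accordingly. It suffices to prove that the new $u$ is zero. Suppose that the open set $\mathcal O=\{z:u(z,\cdot)\ne0\}\subset\mathcal K$ is not empty.

In case (a), let $\rho$ attain its maximum over $\overline{\mathcal O}$ at $z_0=(t_0,x_0)$, and normalize that maximum to be $0$. If $\d\rho(x_0)=0$, then \eqref{cvx} makes $x_0$ a strict local minimum of $\rho$. This is impossible, since $x_0$ is in the closure of the open set $\pi(\mathcal O)$, on which $\rho\le0$. So $\d\rho(x_0)\ne0$. Short segments centered at $z_0$, with directions in $\Theta$, are tame. They end in $\{\rho>0\}$, where $u=0$.

In case (b), $\pi(\overline{\mathcal O})$ is a proper compact subset of the connected manifold $\Sigma$. Choose an open coordinate ball disjoint from it whose boundary touches it at some $x_0$. Let $\rho$ be a defining function of the ball, positive inside, and let $z_0\in\overline{\mathcal O}$ lie over $x_0$. Each lightlike geodesic through $z_0$ meets $\mathcal K$ in a tame segment. A slightly longer segment is still tame, and $u$ vanishes near its ends.

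In both cases, Proposition~\ref{pr_uc} shows that $u(z,\cdot)\in\PP_{m-1}(z)$ for $z$ near $z_0$. As $u$ is orthogonal to that space, it vanishes there. This contradicts $z_0\in\overline{\mathcal O}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_conn}]
Let $G_j$ solve $(X+A_j)G_j=0$ on $\mathcal L$, with $G_j=\mathrm{Id}$ in the far past of each line. Put $G=G_1G_2^{-1}$ and $\mathcal AG=A_1G-GA_2$. Then $(X+\mathcal A)G=0$, and by assumption $G=\mathrm{Id}$ for $|x|\ge R$. Lightlike vectors span the tangent space, so $(\d+\mathcal A)G=0$ on any open set where $G$ is independent of $\theta$. This is the required gauge relation.

Let $r\ge0$ be the least number such that $G$ is independent of $\theta$ for $|x|\ge r$, and suppose $r>0$. Fix $\theta_0$, and let $G_0(z)=G(z,\theta_0)$. Then $u=G-G_0$ vanishes for $|x|\ge r$ and solves \eqref{tr} with the one-form $f=-(\d+\mathcal A)G_0$. Apply Proposition~\ref{pr_uc}, with $\rho=|x|^2-r^2$, at all points of $\{t=0,\ |x|=r\}$. We find $\eps\in(0,r)$ such that $G$ is independent of $\theta$ on $\{|t|<\eps,\ |x|>r-\eps\}$.

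For $x\ne0$, let $\tilde G(t,x)$ solve the radial component of $(\d+\mathcal A)\tilde G=0$, with $\tilde G=\mathrm{Id}$ for $|x|\ge R$. It is analytic in $t$, and it equals $G$ on the set just found. By analytic continuation in $t$, we get $(\d+\mathcal A)\tilde G=0$ on the whole region $|x|>r-\eps$. Each lightlike line through a point of this region reaches $|x|\ge R$, in at least one of its two directions, without leaving the region. Uniqueness for the transport equation gives $G=\tilde G$ there, which contradicts the choice of $r$. Hence $r=0$.
\end{proof}

\end{document}
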